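\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\I}{\mathbb I}
\newcommand{\Hyp}{\mathrm H^4}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[]{Hyperbolic orbifolds with isolated singularities and the fundamental groups of compact pseudo-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely presented group is the fundamental group of a compact pseudo-K\"ahler manifold of complex dimension three. The same holds for every indefinite signature in complex dimension at least three, and it fails in all other cases. The symplectic forms of our threefolds have vanishing first Chern class. Thus the realization theorems of Taubes for complex threefolds and of Fine and Panov for symplectic Calabi-Yau 6-manifolds hold on a single manifold, with compatible structures. The main step is the construction of closed hyperbolic 4-orbifolds with only isolated singularities whose underlying spaces have prescribed fundamental group.
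\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper deals with the topology of compact {\it pseudo-K\"ahler} manifolds, that is, compact complex manifolds carrying a symplectic form of bidegree $(1,1)$. The associated metric may be indefinite, and a basic problem is to decide how much of the topological rigidity of K\"ahler manifolds survives without positivity. Our goal is to settle this problem for the fundamental group. We show that \emph{every finitely presented group is the fundamental group of a compact pseudo-K\"ahler threefold} (Theorem~\ref{main}), and we determine all the dimensions and signatures in which every such group occurs (Theorem~\ref{signatures}).

Fundamental groups of compact K\"ahler manifolds are severely restricted \cite{ABCKT}. On the other hand, every finitely presented group is realized by a compact complex threefold, by a theorem of Taubes \cite{Tau}, and by a closed symplectic 4-manifold, by a theorem of Gompf \cite{Gom}. Fine and Panov \cite{FP2} realized every such group by a closed symplectic 6-manifold with $c_1=0$. Much less is known when the two structures are required on the same manifold, even without any compatibility between them (see, for instance, \cite{BFM}).

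In the compatible case, Latorre and Ugarte \cite{LU} point out the lack of known topological obstructions beyond the symplectic ones. They prove that $b_1\geq 3$ for pseudo-K\"ahler nilmanifolds with an invariant complex structure in complex dimensions two to four, and they suggest that a more general obstruction might exist, at least for nilmanifolds. The same bound is obtained in \cite{CG} for almost abelian nilmanifolds. Our result shows that, for general compact pseudo-K\"ahler manifolds of complex dimension at least three, there is no obstruction in terms of the first Betti number or of any other invariant of the fundamental group.

We use twistor spaces of hyperbolic 4-orbifolds. Their symplectic form goes back to Reznikov \cite{Rez}. Its pseudo-K\"ahler description can be found in \cite{FP1}, where a simply connected symplectic Calabi-Yau manifold is obtained from a quotient of the Davis manifold with isolated singularities. Panov and Petrunin \cite{PP} constructed closed hyperbolic 4-orbifolds whose underlying spaces have arbitrary fundamental group, and reproved Taubes' theorem by resolving their twistor spaces holomorphically. The same twistor spaces are resolved symplectically in \cite{FP2}. However, these orbifolds are singular along surfaces, and over such surfaces the two resolutions are different operations (see Remark~\ref{rotations}). We therefore need closed hyperbolic 4-orbifolds with arbitrary fundamental group and only \emph{isolated} singularities, and most of the paper is devoted to their construction. The closest result of this kind that we know is due to Kapovich \cite{Kap}, who obtained non-compact 3-dimensional examples.

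In Section~\ref{sec:lattice} we single out a family of vertices of the right-angled 120-cell, related to a Hopf fibration of the binary icosahedral group. We prove that the normal closure of the corresponding point reflections is a cocompact lattice with no torsion other than point reflections (Proposition~\ref{lattice}).

In Section~\ref{sec:orbifolds} we show that the finite index subgroups of this lattice give orbifolds with every possible fundamental group (Theorem~\ref{orbifolds}). In the terminology of \cite{PP}, its action is \emph{telescopic}. The key point is Proposition~\ref{reduction}, which reduces the problem to a Coxeter group with seven generators.

In Section~\ref{sec:pK} we resolve the twistor spaces of these orbifolds and write down a pseudo-K\"ahler form on the resolution. We also prove that this form has $c_1=0$ and that the threefolds carry no K\"ahler metric, even when they are simply connected.

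\section{The reflection group of the right-angled 120-cell}\label{sec:lattice}

\noindent Here we construct the lattice from which all our examples are obtained. A \emph{point reflection} of the hyperbolic space $\Hyp$ is an isometry that fixes a point and has differential $-\mathrm{Id}$ there. For a group $H$, we denote by $\Tor H$ the normal subgroup generated by its elements of finite order.

\subsection{Marked tetrahedra in the 600-cell}

Let $\I$ be the binary icosahedral group, seen as a group of 120 unit quaternions. We need the following classical facts (see \cite{Cox,DuV}).

\begin{itemize}
\item $\I$ is the vertex set of a triangulation $T$ of $S^3$, the \emph{600-cell}. Two vertices are adjacent when their spherical distance is $\pi/5$, and the simplices are the sets of pairwise adjacent vertices. Left and right multiplications and inversion are automorphisms of $T$.
\item The positive values of the real part on $\I$ are $1$, $\cos\frac{\pi}{5}$, $\frac12$ and $\cos\frac{2\pi}{5}$.
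\item The link of the vertex $1$ is an icosahedron, on which inversion is the antipodal map. Taking imaginary parts, we regard it as a regular icosahedron in $\mathbb R^3$. Its rotation group is $\I/\{\pm1\}$, acting by conjugation.
\item If $u$ is the unit vector through the center of a face $\tau$ of this icosahedron, then $\omega=e^{\pi u/3}$ belongs to $\I$, and $\tau$ is the set of common neighbors of $1$ and $\omega$.
\end{itemize}

We fix such $\tau$, $u$ and $\omega$. Note that $\omega^3=-1$ and $\omega+\omega^{-1}=1$, and that $v\tau$ is the set of common neighbors of $v$ and $v\omega$, for any $v\in\I$.

\begin{definition}
The \emph{marked} tetrahedra of $T$ are $v\tau\cup\{v\}$ and $v\tau\cup\{v\omega\}$, for $v\in\I$. We call $v$, respectively $v\omega$, the \emph{apex} of the tetrahedron.
\end{definition}

Left multiplications preserve this family, so it is enough to describe it around the vertex $1$. The faces $\tau$ and $\omega^{-1}\tau=\tau^{-1}$ of the icosahedron are opposite. We label the twelve neighbors of $1$ as $e_i,n_i$, with $i\in\mathbb Z/6$, so that these two faces are $\{n_1,n_3,n_5\}$ and $\{n_2,n_4,n_6\}$ in some order, and the edges of the icosahedron are
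\begin{equation}\label{edges}
\{e_i,e_{i+1}\},\quad \{n_i,n_{i+2}\},\quad \{n_i,e_{i-1}\},\quad \{n_i,e_i\},\quad \{n_i,e_{i+1}\}.
\end{equation}
Then $e_i^{-1}=e_{i+3}$ and $n_i^{-1}=n_{i+3}$.

\begin{lemma}\label{local}
After a shift of the indices, the marked tetrahedra containing $1$ are obtained by adding the vertex $1$ to the eight faces
\begin{equation}\label{faces}
\begin{gathered}
\{n_1,n_3,n_5\},\qquad \{n_2,n_4,n_6\},\\
\{e_i,e_{i+1},n_i\},\qquad \{e_i,e_{i+1},n_{i+1}\},\qquad i=1,3,5.
\end{gathered}
\end{equation}
The apex is $1$ in the first line, and it is $n_i$, respectively $n_{i+1}$, in the second. Moreover, every edge of $T$ lies in exactly two marked tetrahedra.
\end{lemma}

\begin{proof}
The tetrahedra with apex $1$ correspond to $\tau$ and $\omega^{-1}\tau$. The others come from the triangles $v\tau$ that contain $1$, that is, from $v\in\tau^{-1}$. For such $v$ we have $(v\omega)^{-1}\in\omega^{-1}\tau=\tau^{-1}$, so $v\mapsto v\omega$ is a bijection from $\tau^{-1}$ to $\tau$. The two vertices of $v\tau$ other than $1$ are common neighbors of $v$ and $v\omega$ in the icosahedron. By \eqref{edges}, this forces $\{v,v\omega\}=\{n_i,n_{i+1}\}$ and $v\tau=\{1,e_i,e_{i+1}\}$ for some $i$. The three pairs $\{v,v\omega\}$ are disjoint, so we may take $i=1,3,5$.

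Each of the twelve vertices appears exactly twice in \eqref{faces}. The last assertion follows by left multiplication.
\end{proof}

\subsection{A lattice whose torsion elements are point reflections}

Consider the right-angled Coxeter group
$$
W=\big\langle\, s_v,\ v\in\I \ \big|\ s_v^2=1,\ \ s_vs_w=s_ws_v \text{ for } v,w \text{ adjacent}\,\big\rangle .
$$
It acts on $\Hyp$ as the cocompact lattice generated by the reflections in the facets of the right-angled 120-cell. For a simplex $\kappa$ of $T$, we put $s_\kappa=\prod_{v\in\kappa}s_v$. If $\kappa$ is a tetrahedron, then $s_\kappa$ is a point reflection. Recall that in any right-angled Coxeter group, an element of finite order is conjugate to a product of pairwise commuting generators. We refer to \cite{Dav} for these facts.

Let $\Lambda$ be the quotient of $W$ by the relations $s_\kappa=1$, for all marked $\kappa$. We denote the projection by $\lambda\colon W\to\Lambda$ and write $\lambda(v)=\lambda(s_v)$. The next result shows that $\lambda$ is a coloring of the facets by vectors over $\mathbb Z/2$ as in \cite{DJ}, except that the four colors at a vertex are allowed to add up to zero.

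\begin{proposition}\label{lattice}
The group $\Lambda$ is finite and abelian, and it is generated by the images of the neighbors of $1$. The kernel of $\lambda$ preserves the orientation of $\Hyp$, and all its non-trivial elements of finite order are point reflections.
\end{proposition}

\begin{proof}
The Hopf map $h(v)=vuv^{-1}$ sends $\I$ onto the 20 vertices of the dodecahedron dual to our icosahedron, and its fibers are the cosets $v\langle\omega\rangle$. The two marked tetrahedra on $v\tau$ give $\lambda(v)=\lambda(v\omega)$. Hence we can write $\lambda(v)=x_{h(v)}$, for some elements $x_d\in\Lambda$ indexed by the vertices $d$ of the dodecahedron.

Conjugation by an element of $\tau$ is a rotation of angle $2\pi/5$ about a vertex of the face $\tau$, so it sends $u$ to a neighbor of $u$. Conjugation by $\omega$ permutes cyclically both $\tau$ and the three neighbors of $u$, so $h$ is a bijection between these sets. By equivariance, $h$ maps a marked tetrahedron with apex $v$ bijectively onto the set formed by $h(v)$ and its three neighbors. The marked relations thus say that
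\begin{equation}\label{dodeca}
x_d\,x_{d'}\,x_{d''}\,x_{d'''}=1 \quad\text{whenever $d',d'',d'''$ are the neighbors of $d$.}
\end{equation}
In particular, by Lemma~\ref{local}, $h$ maps the $n_i$ onto the vertices at distance one from $u$ in the dodecahedral graph, and the $e_i$ onto those at distance two.

In this graph, a vertex at distance $k\geq2$ from $u$ has at most one neighbor at distance $k+1$. By \eqref{dodeca} and induction on the distance, all the $x_d$ lie in the subgroup generated by the $\lambda(e_i)$ and $\lambda(n_i)$. So this subgroup is $\Lambda$, and $\lambda(1)$ is central. Left multiplications induce automorphisms of $\Lambda$, hence every $\lambda(v)$ is central. Thus $\Lambda$ is abelian, and it is finite because it is generated by finitely many involutions.

All the relators of $\Lambda$ have even length, so $\ker\lambda$ preserves the orientation. It remains to see that $\lambda(v)\neq\lambda(w)$ for adjacent $v,w$. The antipodal quotient of the dodecahedral graph is the Petersen graph. Its vertices are the edges of the complete graph $K_5$, two of them being adjacent when they are disjoint. Let $C$ be a 4-cycle in $K_5$ and $\epsilon$ an edge of $K_5$. An even number of edges of $C$ have exactly one endpoint in $\epsilon$. Therefore, an even number of edges of $C$ are equal to or disjoint from $\epsilon$. By \eqref{dodeca}, the characteristic function of $C$ defines a homomorphism $\Lambda\to\mathbb Z/2$.

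If $v,w$ are adjacent, then $h(v)$ and $h(w)$ are at distance one or two, so they define different edges of $K_5$. Some 4-cycle contains exactly one of these edges, and so $\lambda(v)\neq\lambda(w)$.
\end{proof}

We will need smaller generating sets. Call a vertex of $T$ \emph{outer} if it is neither $1$ nor adjacent to $1$, or equivalently, if its real part is at most $\frac12$.

\begin{lemma}\label{generation}
For a neighbor $a$ of $1$, let $U_a$ be the set formed by $1$ and the outer neighbors of $a$.
\begin{itemize}
\item[i)] If $a=e_i$, then $\lambda(U_a)$ generates $\Lambda$.
\item[ii)] If $a=n_i$, then $\lambda(U_a)$ together with either one of $\lambda(n_{i-2})$, $\lambda(n_{i+2})$ generates $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Left multiplication by $b=a^{-1}$ takes $U_a$ to the set of neighbors of $1$ that are not adjacent to $b$, including $b$ itself. The lists \eqref{edges} and \eqref{faces} are invariant under $i\mapsto i+2$ and $i\mapsto 3-i$, so we can suppose that $b=e_1$ in case i) and $b=n_1$ in case ii). Let us write $\Lambda$ additively, omit $\lambda$, and put $x=\lambda(1)$. Then \eqref{faces} gives $n_1=n_2$, $n_3=n_4$, $n_5=n_6$ and
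$$
x=n_1+n_3+n_5=e_1+e_2+n_1=e_3+e_4+n_3=e_5+e_6+n_5 .
$$

If $b=e_1$, then $bU_a=\{e_1,e_3,e_4,e_5,n_3,n_4,n_5\}$. From these elements we obtain successively $x$, $e_6$, $n_1$ and $e_2$, hence all the neighbors of $1$.

If $b=n_1$, then $bU_a=\{n_1,n_2,n_4,n_6,e_3,e_4,e_5\}$. We obtain all the $n_j$, then $x$ and $e_6$, and either one of $e_1,e_2$ gives the other. Now, $b$ takes the marked tetrahedron $\{1,n_{i-2},n_i,n_{i+2}\}$, whose apex is $1$, to a marked tetrahedron containing $1$ with apex $n_1$. The latter is $\{1,e_1,e_2,n_1\}$, so $b$ takes $\{n_{i-2},n_{i+2}\}$ to $\{e_1,e_2\}$.

In both cases we conclude by Proposition~\ref{lattice}.
\end{proof}

\section{Hyperbolic 4-orbifolds with isolated singularities\\ and prescribed fundamental group}\label{sec:orbifolds}

\noindent In this section we study the finite index subgroups of $\ker\lambda$. Our main result about them is the following one:

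\begin{theorem}\label{orbifolds}
For every finitely presented group $G$, there is a subgroup $\Gamma$ of finite index in $\ker\lambda$ such that $\Gamma/\Tor\Gamma\cong G$. Hence, $\Gamma\backslash\Hyp$ is a closed orientable hyperbolic orbifold, all its singularities are isolated and modeled on $\mathbb R^4/\{\pm1\}$, and its underlying space has fundamental group $G$.
\end{theorem}

The second sentence follows from the first one, Proposition~\ref{lattice} and Armstrong's isomorphism $\pi_1(\Gamma\backslash\Hyp)\cong\Gamma/\Tor\Gamma$ (see \cite{Arm}).

To prove the first one we use an auxiliary group. Let $\Delta$ be the right-angled Coxeter group with generators $r_0,r_1,r_2,r_3,c_1,c_2,c_3$ and with the eleven commuting pairs
\begin{equation}\label{Delta}
\begin{gathered}
\{r_0,r_2\},\quad \{r_0,r_3\},\quad \{r_1,r_3\},\qquad \{c_1,r_3\},\quad \{c_3,r_0\},\\
\{c_i,r_{i-1}\},\quad \{c_i,r_i\},\qquad i=1,2,3 .
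\end{gathered}
\end{equation}
We distinguish the following set of involutions of $\Delta$:
$$
R=\{\,c_ir_{i-1},\ c_ir_i \mid i=1,2,3\,\}\cup\{c_1r_0r_3\}.
$$
The proof has three steps. In Section~\ref{subsec:pairing} we realize $G$ by gluing 3-dimensional polyhedra. In Section~\ref{subsec:flags} we let $\Delta$ act on the flags of these polyhedra, and we recover $G$ from a stabilizer. In Section~\ref{subsec:reduction} we transfer the result to $\ker\lambda$. The first two steps adapt two ideas present in \cite{PP}, namely, the use of cones over $\RP^2$ (see also \cite{Qui}) and the use of discs with two cone points of order two to kill loops.

\subsection{Construction of a face-pairing}\label{subsec:pairing}

By a \emph{face-pairing} we mean a finite family of 3-balls, whose boundaries have regular cell decompositions into polygons, together with a pairing of the polygons by cellular homeomorphisms. A polygon may be paired with itself only if it has an even number of sides and the pairing is the half-turn. We denote by $K$ the quotient space, and by $K^\circ$ the complement in $K$ of the vertices of the polygons.

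\begin{lemma}\label{pairing}
For every finitely presented group $G$, there is a face-pairing such that $K^\circ$ is connected, $\pi_1(K^\circ)\cong G$, and no edge is identified with itself in reverse.
\end{lemma}

\begin{proof}
We work in the piecewise linear category. Take a handlebody whose fundamental group is free on the generators of $G$, and draw the relators on its boundary as closed curves in general position.

Given a point of the boundary, glue a cone over $\RP^2$ to the handlebody, identifying a disc in the base of the cone with a small disc around the point. This does not change the fundamental group. On the boundary surface the disc is replaced by a M\"obius band, which we identify with the real blow-up of the disc at the point. We replace the arcs through the point by their strict transforms. The old and the new arcs lie in the cone, so the homotopy classes of the curves do not change.

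Applying this operation at all the double points, we make the curves simple and disjoint. Applying it at one more point of each one-sided curve, we make them two-sided. We then attach a 2-handle along each curve. The result is a compact space with fundamental group $G$, which is a 3-manifold with boundary away from the finite set $P$ of tips of the cones.

Let $K$ be obtained by coning off each boundary component. Triangulate $K$ so that all the cone points are vertices and the closed stars of the points of $P$ are disjoint. For $p\in P$, cut its link $\RP^2$ along a one-sided simple closed edge path, of length $k\geq3$. We get a triangulated disc with $2k$ boundary edges. The cone over this disc is a ball, bounded by the disc and by the cone over its boundary circle, which we regard as a single $2k$-gon. The star of $p$ is the quotient of this ball by the half-turn of the $2k$-gon.

These balls and the remaining tetrahedra form a face-pairing with quotient $K$. Its edges are edges of the triangulation, so none of them is reversed. The points of $P$ are now centers of polygons, so they belong to $K^\circ$. Thus $K^\circ$ is obtained from $K$ by removing the cone points of the boundary components and finitely many manifold points, and $\pi_1(K^\circ)\cong G$.
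\end{proof}

\subsection{The action of $\Delta$ on flags}\label{subsec:flags}

We next translate Lemma~\ref{pairing} into a statement about $\Delta$.

\begin{proposition}\label{telescopic}
For every finitely presented group $G$, there is a subgroup $\Delta'$ of finite index in $\Delta$ such that $\Delta'/\Tor\Delta'\cong G$, and every non-trivial element of finite order of $\Delta'$ is conjugate in $\Delta$ to an element of $R$.
\end{proposition}

\begin{proof}
Take the face-pairing of Lemma~\ref{pairing}. Let $\Omega$ be the finite set of flags (vertex, edge, polygon) in the boundaries of the balls, before gluing. Let $r_0$, $r_1$ and $r_2$ change, respectively, only the vertex, the edge and the polygon of a flag, and let $r_3$ apply the pairing of its polygon. These are involutions without fixed points. For $|i-j|\geq2$, the involutions $r_i$ and $r_j$ commute, and $r_ir_j$ has no fixed points either.

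Let $\mathcal G$ be the graph with vertex set $\Omega$ and one edge labeled $r_i$ for each pair $\{x,r_ix\}$. An \emph{$(i,j)$-cycle} is a component of the subgraph with labels $r_i,r_j$. The flags of a self-paired $2k$-gon form a $(0,1)$-cycle of length $4k$, on which $r_3$ acts as the half-turn. A \emph{half-loop} is a loop formed by one half of such a cycle and an edge labeled $r_3$.

The space $K$ is glued from the tetrahedra of the barycentric subdivisions of the balls, one for each flag, and $\mathcal G$ is the dual graph. So $\mathcal G$ is connected, and it is a deformation retract of the complement of the edges of these tetrahedra. Restoring the open edges kills the $(i,j)$-cycles in the fundamental group. To arrive at $K^\circ$ we must also restore the barycenters of the balls, polygons and edges. Their links are spheres, except for the self-paired polygons, where the link is $\RP^2$ and its fundamental group is generated by any half-loop. By van Kampen's theorem,
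\begin{equation}\label{presentation}
G\cong\pi_1(\mathcal G)\big/\big\langle\!\big\langle\, (i,j)\text{-cycles},\ \text{half-loops}\,\big\rangle\!\big\rangle .
\end{equation}

\smallskip
\noindent $\bullet$ \emph{The action of $c_i$.} On each $(i-1,i)$-cycle, we let $c_i$ act as a reflection whose axis passes through the midpoints of two opposite edges. Such a reflection fixes no flag and preserves the labels, so it commutes with $r_{i-1}$ and $r_i$. For $c_2$ the reflections are arbitrary.

Since no edge of $K$ is reversed, $r_0$ exchanges the $(2,3)$-cycles in pairs. We choose $c_3$ on one cycle of each pair and transport it to the other by $r_0$. In the same way we choose $c_1$ on the pairs of distinct $(0,1)$-cycles exchanged by $r_3$. On the cycle of a self-paired polygon, opposite edges have the same label and $r_3$ commutes with every reflection. There we choose $c_1$ so that $c_1r_3$ is a reflection whose axis passes through two edges labeled $r_0$.

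All the relations \eqref{Delta} hold, so $\Delta$ acts transitively on $\Omega$. Let $\Delta'$ be the stabilizer of a flag.

\smallskip
\noindent $\bullet$ \emph{The torsion of $\Delta'$.} The non-trivial products of pairwise commuting generators that are not in $R$ are
$$
r_i,\quad r_0r_2,\quad r_0r_3,\quad r_1r_3,\quad c_i;\qquad c_3r_0,\quad c_3r_0r_2,\quad c_3r_0r_3;\qquad c_1r_3,\quad c_1r_1r_3 .
$$
We already know that those in the first group fix no flag. Those in the second group move every $(2,3)$-cycle. Those in the third group move every $(0,1)$-cycle except the ones of self-paired polygons, and there they fix no flag by the choice of $c_1$. This proves the assertion about elements of finite order. Note also that $c_1r_0r_3$ has fixed flags in every self-paired polygon, and only there.

\smallskip
\noindent $\bullet$ \emph{The quotient $\Delta'/\Tor\Delta'$.} Add to $\mathcal G$ a \emph{chord} for each pair $\{x,c_ix\}$, and attach a 2-cell for each flag and each commutator of a pair in \eqref{Delta}. Since the generators act without fixed points, this complex has fundamental group $\Delta'$. By the previous step, we get $\Delta'/\Tor\Delta'$ by also attaching a 2-cell along the loop spelled by $t$ at $x$, for each $t\in R$ and each flag $x$ fixed by $t$.

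The chords of $c_i$ in an $(i-1,i)$-cycle are parallel. Two consecutive chords bound a square, given by the commutator of $c_i$ with $r_{i-1}$ or $r_i$. Each of the two extreme chords bounds a bigon, given by $c_ir_{i-1}$ or $c_ir_i$. These cells form a disc. Hence, the relations involving only $c_i,r_{i-1},r_i$ say exactly that the cycle is trivial and that each chord is homotopic to an arc of the cycle.

The commutators of $r_i$ and $r_j$, for $|i-j|\geq2$, kill the remaining $(i,j)$-cycles. Once the chords are replaced by arcs, they also imply the relations given by the pairs $\{c_1,r_3\}$ and $\{c_3,r_0\}$. Finally, the loops spelled by $c_1r_0r_3$ become half-loops, at least one for each self-paired polygon. We obtain precisely the group \eqref{presentation}.
\end{proof}

\subsection{Reduction of the reflection group}\label{subsec:reduction}

We define a homomorphism $\mu\colon W\to\Delta$ by the following table, and by $\mu(s_v)=1$ for all other $v$:
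$$
\begin{array}{|c||c|c|c|c|c|c|c|c|}
\hline
v & e_4 & n_2 & n_5 & n_4 & e_3 & e_1 & n_1 & e_5\\
\hline
\mu(s_v) & r_0 & r_1 & r_2 & r_3 & c_1 & c_2 & c_2 & c_3\\
\hline
\end{array}
$$
We call these eight vertices \emph{active}. By \eqref{edges}, they span twelve edges. One is $\{e_1,n_1\}$, and the others correspond exactly to the eleven pairs in \eqref{Delta}. In particular, $\mu$ is well defined. The remaining vertices are called \emph{passive}. They are $1,e_2,e_6,n_3,n_6$ and the outer vertices.

\begin{proposition}\label{reduction}
The homomorphism $(\mu,\lambda)\colon W\to\Delta\times\Lambda$ is surjective, and its kernel is generated by point reflections.
\end{proposition}

\begin{proof}
Let $\overline W$ be the quotient of $W$ by the relations $s_\kappa=1$, for the marked $\kappa$ such that $\mu(s_\kappa)=1$. We denote by $\bar s_v$ the class of $s_v$. Both $\mu$ and $\lambda$ factor through $\overline W$, and it suffices to show that $(\mu,\lambda)\colon\overline W\to\Delta\times\Lambda$ is an isomorphism. Let $L\subset\overline W$ be the subgroup generated by the $\bar s_v$ with $v$ outer.

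\smallskip
\noindent $\bullet$ \emph{The map $\lambda\colon L\to\Lambda$ is an isomorphism.} Let $Y=\{v\in\I\mid \re v\leq0\}$. Since $\frac\pi2-\frac\pi5>\frac\pi5$, a simplex with a vertex in $Y$ has only outer vertices. Suppose that $v\in Y$ and that $w=v\omega^{\pm1}$ is outer. Then the two marked tetrahedra on the triangle between $v$ and $w$ have only outer vertices, so $\bar s_v=\bar s_w$.

A coset of $\langle\omega\rangle$ is a regular hexagon in a great circle, so it meets $Y$ in a non-empty set of consecutive vertices. Moreover, any outer vertex $w$ satisfies
$$
\re(w\omega)+\re(w\omega^{-1})=\re w\leq\tfrac12<2\cos\tfrac{2\pi}{5}.
$$
As $\cos\frac{2\pi}5$ is the least positive real part, one of $w\omega^{\pm1}$ lies in $Y$. It follows that all the outer vertices $w$ of a coset $v\langle\omega\rangle$ give the same element $\bar s_w$. We call it $z_v$. Thus $z_v\in L$ is defined for every $v\in\I$, and it satisfies $z_{-v}=z_v$ and $\lambda(z_v)=\lambda(v)$.

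For any simplex $\kappa$, one of $\pm\kappa$ has a vertex in $Y$ and so has only outer vertices. Furthermore, $-\kappa$ is marked if $\kappa$ is. Therefore, the $z_v$ satisfy all the defining relations of $\Lambda$. This gives a surjection $\Lambda\to L$, which is inverse to $\lambda$.

\smallskip
\noindent $\bullet$ \emph{If $v$ is passive, then $\bar s_v\in L$.} Let $a\in\{e_2,e_6,n_3,n_6\}$, and let $a'$ be the vertex opposite to $1$ in the icosahedral link of $a$. By Lemma~\ref{local}, the edge $\{a,a'\}$ lies in a marked tetrahedron. Its three vertices other than $a$ are outer, so $\bar s_a\in L$.

It remains to consider $v=1$. The edge $\{e_1,n_1\}$ lies in two marked tetrahedra. One is $\{1,e_1,e_2,n_1\}$. By \eqref{faces} the other does not contain $1$, so each of its two remaining vertices is $e_2$, $e_6$ or outer. Both tetrahedra satisfy $\mu(s_\kappa)=c_2^2=1$. The second one gives
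\begin{equation}\label{contract}
\bar s_{e_1}\bar s_{n_1}\in L,
\end{equation}
and then the first one gives $\bar s_1\in L$.

\smallskip
\noindent $\bullet$ \emph{The subgroup $L$ is central.} Let $a$ be active. All the vertices of $U_a$ are passive. If $a=n_i$, then one of $n_{i\pm2}$ is $n_3$ or $n_6$, which are passive too. By Lemma~\ref{generation} and the two previous steps, $L$ is generated by the $\bar s_v$ with $v$ a passive neighbor of $a$. Hence $\bar s_a$ commutes with $L$. Since $L$ is abelian and contains all the other generators, it is central.

\smallskip
We can now finish the proof. For $a$ active, put $y_a=\bar s_az_a$, so that $(\mu,\lambda)(y_a)=(\mu(s_a),1)$. These elements have square $1$, and they commute when the vertices are adjacent. By \eqref{contract}, the product $y_{e_1}y_{n_1}$ lies in $L\cap\ker\lambda$, so $y_{e_1}=y_{n_1}$. Thus the $y_a$ satisfy the defining relations of $\Delta$. Together with $\Lambda\cong L$, they define a surjective homomorphism $\Delta\times\Lambda\to\overline W$ whose composition with $(\mu,\lambda)$ is the identity. So both maps are isomorphisms.
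\end{proof}

\begin{lemma}\label{lifts}
Every element of $R$ equals $\mu(s_\kappa)$ for some marked tetrahedron $\kappa$.
\end{lemma}

\begin{proof}
Five of the seven elements are obtained directly from \eqref{faces}:
$$
\begin{array}{lll}
c_1r_0:\ \{1,e_3,e_4,n_3\}, & c_2r_1:\ \{1,e_1,e_2,n_2\}, & c_3r_2:\ \{1,e_5,e_6,n_5\},\\[3pt]
c_1r_0r_3:\ \{1,e_3,e_4,n_4\}, & c_2r_2:\ \{1,n_1,n_3,n_5\}. &
\end{array}
$$
The elements $c_1r_1$ and $c_3r_3$ correspond to the edges $\{e_3,n_2\}$ and $\{e_5,n_4\}$. Each of these edges lies in exactly one triangle of active vertices, namely, $\{e_3,n_2,n_4\}$ and $\{e_4,e_5,n_4\}$ respectively. Such a triangle lies in two tetrahedra, and the one containing $1$ is not marked. Hence, at least one of the two marked tetrahedra containing the edge has no further active vertex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orbifolds}]
Take $\Delta'$ as in Proposition~\ref{telescopic}, and set $\Gamma=\ker\lambda\cap\mu^{-1}(\Delta')$. This subgroup has finite index in $W$. By Proposition~\ref{reduction}, the map $\mu\colon\Gamma\to\Delta'$ is surjective and its kernel is contained in $\Tor\Gamma$. Clearly, $\mu(\Tor\Gamma)\subset\Tor\Delta'$.

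Conversely, a non-trivial element of finite order of $\Delta'$ has the form $\mu(\gamma)\,t\,\mu(\gamma)^{-1}$, with $\gamma\in W$ and $t\in R$. By Lemma~\ref{lifts}, it is the image of an involution $\gamma s_\kappa\gamma^{-1}$ with $\kappa$ marked, and this involution lies in $\Gamma$. So $\mu(\Tor\Gamma)=\Tor\Delta'$, and $\Gamma/\Tor\Gamma\cong\Delta'/\Tor\Delta'\cong G$.
\end{proof}

\section{Pseudo-K\"ahler manifolds with prescribed fundamental group}\label{sec:pK}

\noindent In this section we apply Theorem~\ref{orbifolds} to pseudo-K\"ahler geometry. A \emph{pseudo-K\"ahler} structure on a complex manifold $(X,J)$ is a closed non-degenerate real $(1,1)$-form $F$. Its metric $g(U,V)=F(U,JV)$ has signature $(2p,2q)$, with $p+q=\dim_{\mathbb C}X$. We denote by $c_1(X,F)$ the first Chern class of the symplectic manifold $(X,F)$, which in general differs from that of $J$. All manifolds are connected.

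\begin{theorem}\label{main}
For every finitely presented group $G$, there is a compact complex threefold $X$ with a pseudo-K\"ahler structure $F$ of signature $(4,2)$ such that $\pi_1(X)\cong G$. Moreover, $c_1(X,F)=0$ in $H^2(X;\mathbb Z)$, and the complex manifold $X$ admits no K\"ahler metric.
\end{theorem}

From now on, $\Gamma$ is the lattice associated to $G$ by Theorem~\ref{orbifolds}. We construct $X$ and $F$ in Section~\ref{subsec:resolution}, and we prove the remaining assertions in Section~\ref{subsec:topology}.

\subsection{Resolution of the twistor space}\label{subsec:resolution}

We recall the quaternionic description of the twistor space of $\Hyp$ (see \cite{FP1}). Write the points of $\mathbb C^4$ as $z=(z',z'')$, where $z'=(z_1,z_2)$ and $z''=(z_3,z_4)$ are also seen as quaternions. Let
$$
D=\{[z]\in\CP^3 \mid |z''|<|z'|\},\qquad F_0=-i\,\partial\bar\partial\log\big(|z'|^2-|z''|^2\big).
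$$
The group $\mathrm{Sp}(1,1)\subset\mathrm U(2,2)$ acts transitively and holomorphically on $D$, preserving $F_0$. The quotient $\mathrm{Sp}(1,1)/\{\pm1\}$ is the group of orientation preserving isometries of $\Hyp$, seen as the unit ball in the quaternions. The map $\pi\colon D\to\Hyp$ given by $\pi([z])=z''(z')^{-1}$ is an equivariant fibration whose fibers are projective lines. The point reflection at the origin acts by $\sigma[z':z'']=[z':-z'']$, and its fixed set in $D$ is the fiber $\ell=\{z''=0\}$.

Consequently, $\Gamma\backslash D$ is a compact complex orbifold, singular exactly along the fibers over the finitely many singular points of $\Gamma\backslash\Hyp$. Put $t=|z''|^2/|z'|^2$. For small $t_0>0$, these fibers have disjoint neighborhoods isomorphic to $\{t<t_0\}/\langle\sigma\rangle$, with the form induced by $F_0$.

The blow-up of $D$ along $\ell$ is covered by the chart
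$$
x=z_2/z_1,\qquad y=z_4/z_3,\qquad \zeta=z_3/z_1,
$$
and by the three charts obtained from it by exchanging $z_1$ with $z_2$, or $z_3$ with $z_4$. The involution $\sigma$ lifts to $(x,y,\zeta)\mapsto(x,y,-\zeta)$. So the quotient is smooth, with coordinates $(x,y,\xi)$, where $\xi=\zeta^2$. Its exceptional divisor $E=\{\xi=0\}$ is $\CP^1\times\CP^1$, and the normal bundle of $E$ has degree $-2$ on the curves where $x$ is constant.

Performing this resolution at every singular fiber, we get a compact complex threefold $X$ with disjoint exceptional divisors $E_1,\ldots,E_m$. We denote their complement by $X^*$.

\begin{proposition}\label{metric}
The threefold $X$ has a pseudo-K\"ahler structure $F$ of signature $(4,2)$, equal to $F_0$ outside the neighborhoods $\{t<t_0\}$ of the exceptional divisors.
\end{proposition}

\begin{proof}
We use a Calabi-type ansatz \cite{Cal}. Consider the Fubini-Study forms $\alpha=i\,\partial\bar\partial\log(1+|x|^2)$ and $\beta=i\,\partial\bar\partial\log(1+|y|^2)$, which do not depend on the chart. We have
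\begin{equation}\label{t2}
t^2=|\xi|^2\,\frac{(1+|y|^2)^2}{(1+|x|^2)^2}.
\end{equation}
Thus, away from $E$ the function $\rho=\log t$ satisfies $i\,\partial\bar\partial\rho=\beta-\alpha$, and $\{dx,dy,\partial\rho\}$ is a basis of $(1,0)$-forms. For a smooth function $\psi(\rho)$ with primitive $\Psi$, the real $(1,1)$-form
$$
F_\psi=-\alpha+i\,\partial\bar\partial\,\Psi(\rho)=-(1+\psi)\,\alpha+\psi\,\beta+\psi'\,i\,\partial\rho\wedge\bar\partial\rho
$$
is closed. If $\psi>0$ and $\psi'>0$, then it is non-degenerate of signature $(4,2)$.

Since $F_0=-\alpha-i\,\partial\bar\partial\log(1-t)$, the form $F_0$ corresponds to the positive increasing function $\psi_0=e^\rho/(1-e^\rho)$. In particular, by homogeneity, $F_0$ has signature $(4,2)$ on all of $D$. For small $\varepsilon>0$, we can choose $\psi$ with $\psi'>0$ such that $\psi=\psi_0$ for $t\geq t_0/2$, and $\psi=\varepsilon+e^{2\rho}$ for $t$ close to $0$. Then $\psi>0$, and near $E$ we get
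$$
F_\psi=-(1+\varepsilon)\,\alpha+\varepsilon\,\beta+\tfrac i2\,\partial\bar\partial\,t^2 .
$$
By \eqref{t2}, this form extends smoothly across $E$. At the points of $E$ its last term is a positive multiple of $i\,d\xi\wedge d\bar\xi$, so the extension is non-degenerate. We take $F=F_\psi$ near each $E_j$, and $F=F_0$ elsewhere.
\end{proof}

\begin{remark}\label{rotations}
The argument works because $F_0$ is definite on the normal bundle of $\ell$. In contrast, a rotation of angle $\pi$ about a plane of $\Hyp$ acts on $D$, up to conjugation, as $\mathrm{diag}(1,-1,1,-1)$. The normal bundles of its two fixed curves have signature $(2,2)$, so their complex and symplectic orientations are opposite. The complex and the symplectic resolutions then insert in a normal slice spheres of self-intersection $-2$ for opposite orientations. This is why we cannot use the orbifolds of \cite{PP,FP2}.
\end{remark}

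\subsection{Topology of the resolution}\label{subsec:topology}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(X,F)$ be as in Proposition~\ref{metric}. Three properties remain to be checked.

\smallskip
\noindent $\bullet$ \emph{The fundamental group.} We have $X^*=\Gamma\backslash D^*$, where $D^*\subset D$ is a 2-sphere bundle over the complement of a discrete set in $\Hyp$. So $D^*$ is simply connected. As $\Gamma$ acts freely on it, $\pi_1(X^*)\cong\Gamma$. The group $\pi_1(X)$ is obtained by killing a meridian of each $E_j$. A meridian is a circle in the coordinate $\xi$. It lifts to a path from $\zeta$ to $-\zeta$, so it represents the point reflection at the corresponding singular point. Every non-trivial element of finite order of $\Gamma$ is conjugate to one of these. Hence $\pi_1(X)\cong\Gamma/\Tor\Gamma\cong G$.

\smallskip
\noindent $\bullet$ \emph{The first Chern class.} Choose an orthogonal splitting $TX=T^+\oplus T^-$ into complex subbundles on which $g$ is positive and negative definite. The almost complex structure equal to $J$ on $T^+$ and to $-J$ on $T^-$ is positively compatible with $F$. Thus
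$$
c_1(X,F)=c_1(TX)-2\,c_1(T^-),
$$
and this class does not depend on the choice of $T^-$.

On $X^*$, the forms $F$ and $F_0$ are joined by a path of pseudo-K\"ahler forms, given by the convex combinations of $\psi$ and $\psi_0$. So there we may compute with the invariant splitting for $F_0$, in which $T^-$ is tangent to the fibers of $\pi$. The stabilizer of $[1:0:0:0]$ in $\mathrm{Sp}(1,1)$ consists of the matrices $\mathrm{diag}(e^{i\theta},e^{-i\theta},A)$, with $A\in\mathrm{SU}(2)$. It acts by $e^{-2i\theta}$ on $T^-$ and by $e^{-i\theta}A$ on $T^+$. Therefore $\det T^+\cong T^-$ equivariantly, as observed in \cite{FP1}, and $c_1(X,F)$ vanishes on $X^*$.

By the exact sequence of the pair $(X,X^*)$ and the Thom isomorphism, $c_1(X,F)=\sum_jk_j[E_j]$ for some integers $k_j$. Let $C\subset E_j$ be a curve on which $x$ is constant. Along $C$ we may take $T^-$ to be the trivial bundle tangent to the other ruling of $E_j$, and $TX|_C$ has degree $2+0-2=0$. Hence $0=c_1(X,F)\cdot C=-2k_j$, and so $c_1(X,F)=0$.

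\smallskip
\noindent $\bullet$ \emph{Non-existence of K\"ahler metrics.} The open set $X^*$ is a union of rational curves, the fibers of $\pi$, on which $TX$ restricts to $\mathcal O(2)\oplus\mathcal O(1)^{\oplus2}$. So $X$ has no non-zero holomorphic 2-forms. If $X$ were K\"ahler, it would be projective by Kodaira's theorem, and $D^*$ would carry a non-constant $\Gamma$-invariant meromorphic function $f$. A meromorphic function on a connected neighborhood of a line in $\CP^3$ is rational \cite{HM}, so $f$ is rational. By Borel's density theorem \cite{Bor}, the preimage of $\Gamma$ in $\mathrm{Sp}(1,1)$ is Zariski dense in the complexification $\mathrm{Sp}(4,\mathbb C)$. Hence $f$ is invariant under this group, which acts transitively on $\CP^3$. This is a contradiction.
\end{proof}

\subsection{Other dimensions and signatures}

Theorem~\ref{main} provides the lowest possible dimension, and it allows us to decide all the other cases.

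\begin{theorem}\label{signatures}
Let $p,q\geq0$ be integers. Every finitely presented group is the fundamental group of a compact pseudo-K\"ahler manifold of signature $(2p,2q)$ if and only if $p\geq1$, $q\geq1$ and $p+q\geq3$. In particular, every finitely presented group is the fundamental group of a compact neutral K\"ahler manifold of complex dimension $2k$, that is, of signature $(2k,2k)$, for each $k\geq2$.
\end{theorem}

\begin{proof}
Suppose that the three inequalities hold. Changing the sign of the form if necessary, we can assume $p\geq2$. Take $X\times\CP^{p-2}\times\CP^{q-1}$, with $X$ as in Theorem~\ref{main}. We use $F$ on the first factor, the Fubini-Study form on the second, and minus the Fubini-Study form on the third.

For the converse, consider the free group of rank two. It has a subgroup of index two that is free of rank three. Since compact K\"ahler manifolds have even first Betti number, it is not the fundamental group of any of them. This excludes the case $pq=0$. It also excludes $p=q=1$, because a compact complex surface with even first Betti number is K\"ahler \cite[Theorem IV.3.1]{BHPV}.
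\end{proof}

Our threefolds contain rational curves on which the canonical bundle has degree $-4$, so they carry no Ricci-flat pseudo-K\"ahler metric. The neutral Calabi-Yau nilmanifolds of \cite{LU} show that, in indefinite signature, Ricci-flatness does not force the fundamental group to be virtually abelian. We leave open the following question: \emph{Which finitely presented groups are fundamental groups of compact neutral Calabi-Yau manifolds?}

\end{document}
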